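\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{que}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\title{Dissipative disc maps and measures with discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all invariant measures of a smooth area-contracting embedding of the disc with zero entropy have discrete spectrum. The main step needs no assumption on entropy: such a map is mildly dissipative, in the sense of Crovisier and Pujals, unless it has a saddle connection. Consequently the closing lemma and Tresser's period-doubling description of zero entropy, known for H\'enon maps with Jacobian $|b|<1/4$, hold in the whole range $0<|b|<1$.
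\end{abstract}

\maketitle

\section{Introduction}

A \emph{dissipative disc map} is a $C^r$ embedding $f$, $r>1$, of a closed planar disc $D$ into its interior such that $|\det Df|<1$. Its \emph{attractor} $A=\bigcap_{n\ge0}f^n(D)$ carries all invariant measures. The attractor is a continuum of zero area, so it is either a point or one-dimensional.

Our interest in these continua comes from Sarnak's conjecture \cite{S}, which predicts that the M\"obius function $\boldsymbol\mu$ satisfies
\begin{equation}\label{eq:sarnak}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\boldsymbol\mu(n)\varphi(f^n(x))=0
\end{equation}
for every zero-entropy system, every point $x$ and every continuous function $\varphi$. By \cite[Theorem 1.2]{HWY}, this is true when all invariant measures have discrete spectrum. Li, Oprocha and Zhang \cite{LOZ} verified that condition on graphs and quasi-graphs, and asked on which one-dimensional continua it follows from zero entropy. It does not follow on dendrites with uncountably many endpoints \cite{LOZ}. Fory\'s-Krawiec, Hant\'akov\'a, Kupka, Oprocha and Roth \cite{FHKOR} proved that it does when the endpoint set has countable closure. These arguments rely on arcs and cut points, whereas the continua produced by smooth dynamics need not be locally or arcwise connected. This suggests the following smooth counterpart of their problem.

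\begin{que}\label{que:main}
Must every invariant measure of a zero-entropy dissipative disc map have discrete spectrum?
\end{que}

For area-preserving maps the answer is negative \cite{AK}. For dissipative maps with zero entropy, Le Calvez and Tal \cite{LT} showed that nontrivial stable transitive sets are infinitely renormalizable. The closest earlier work is that of Crovisier and Pujals \cite{CP} and of Crovisier, Pujals and Tresser \cite{CPT}. They assume that $f$ is \emph{mildly dissipative}: for every ergodic measure not carried by a hyperbolic sink, both branches of almost every stable curve reach $\partial D$. Under this hypothesis \cite{CP} reduces the dynamics to a real tree and proves a closing lemma, while \cite{CPT} describes zero-entropy maps by periodic orbits and generalized odometers and proves Tresser's conjecture on period doubling. The hypothesis was verified for maps close to one-dimensional ones and for H\'enon maps with Jacobian $|b|<1/4$. That bound comes from Wiman's theorem on entire functions, used as in \cite{DL}.

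In this paper we answer Question~\ref{que:main} affirmatively, and we do so by showing that mild dissipation is almost automatic. In Section~\ref{sec:sep} we prove that, for every dissipative disc map and every aperiodic ergodic measure, both branches of almost every stable curve reach $\partial D$. A stable branch of a periodic point can avoid $\partial D$ only by ending at a periodic point. Thus saddle connections are the only obstruction to mild dissipation (Theorem~\ref{thm:mild}). In Section~\ref{sec:spectrum} we treat stable curves like cut points of a dendrite. When the entropy is zero, with or without connections, we show that every ergodic measure is periodic or isomorphic to an odometer, that every invariant measure has discrete spectrum, and that \eqref{eq:sarnak} holds (Theorem~\ref{thm:spectrum}). In Section~\ref{sec:henon} we exclude connections for H\'enon maps. Our results, the closing lemma of \cite{CP} and the description of periods in \cite{CPT} then apply for all $0<|b|<1$ (Theorem~\ref{thm:henon}). We do not consider arbitrary continuous maps of the attractor, and we leave the case $r=1$ open.

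\section{Preliminaries}

Fix a dissipative disc map $f$ on a disc $D$ with smooth boundary, and let $M$ be the interior of $D$. We extend $f$ arbitrarily to a homeomorphism of $\R^2$. The set $\R^2\setminus A$ is connected and dense, so no subset of $A$ separates the plane. In particular, $A$ contains no simple closed curve.

A \emph{crosscut} of an open topological disc $U$ is a relatively closed subset homeomorphic to $\R$. By the Jordan curve theorem its complement in $U$ has two components, its \emph{sides}, and the crosscut is the boundary in $U$ of each of them.

All measures are Borel probability measures. An ergodic measure is \emph{aperiodic} if it is not carried by a periodic orbit, or equivalently if it has no atoms. An invariant measure $\mu$ has \emph{discrete spectrum} if $L^2(\mu)$ has an orthonormal basis of eigenfunctions of $\varphi\mapsto\varphi\circ f$. An \emph{odometer} is an infinite inverse limit of cyclic permutations of finite sets.

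Choose $\eta>0$ with $|\det Df|\le e^{-4\eta}$. Then choose $\theta\in(e^{-\eta/2},1)$ and $\eps>0$ such that
\[
\theta':=e^{\eta/2}\theta-\eps>1,\qquad e^{-5\eta/2}+\eps\le e^{-2\eta}.
\]
We use the maximum norm and write points of $Q=[-1,1]^2$ as $(u,v)$. The words left and right refer to $u$. Call $z\in A$ \emph{regular} if there are $\ell\ge1$ and affine isomorphisms $\Psi_n$ of $\R^2$, $n\ge0$, with $\Psi_n(0)=f^n(z)$ and $B_n(z):=\Psi_n(Q)\subset M$, such that:
\begin{enumerate}
\item[(R1)] $\|D\Psi_n\|\le\ell e^{-\eta n}$ and $\|D\Psi_n^{-1}\|\le\ell e^{3\eta n/2}$;
\item[(R2)] on $Q$ the map $g_n=\Psi_{n+1}^{-1}\circ f\circ\Psi_n$ is the sum of an $\eps$-Lipschitz map and a linear map $(u,v)\mapsto(\alpha_nu,\beta_nv)$ with $\alpha_n\ge e^{\eta/2}$ and $|\beta_n|\le e^{-5\eta/2}$.
\end{enumerate}
The boxes $B_n(z)$ shrink, so even a neutral direction looks expanding in these charts.

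\begin{prop}\label{prop:pesin}
If an ergodic measure is not carried by a hyperbolic periodic sink, then almost every point $z$ is regular. Moreover, $\ell$ and $\Psi_n$ can be chosen as Borel functions of $z$, with $D\Psi_0$ taking countably many values.
\end{prop}
\begin{proof}
The Lyapunov exponents satisfy $\lambda^-+\lambda^+\le-4\eta$. They are not both negative, since otherwise the measure is carried by a hyperbolic sink \cite[Supplement]{KH}. Hence $\lambda^-\le-4\eta$ and $\lambda^+\ge0$. Take Pesin's Lyapunov charts \cite[Theorem S.3.1]{KH} with a tolerance much smaller than $\eps$ and $\eta$. Precompose the chart at $f^n(z)$ with multiplication by $\rho(z)e^{-\eta n}$, where $\rho(z)>0$ is small, and reverse the first coordinate where needed to make $\alpha_n$ positive. Finally, replace $D\Psi_0$ by a sufficiently close rational matrix.
\end{proof}

We record the usual consequences of (R2). We have $g_n(Q)\subset\{|v|\le\theta\}$, and $g_n$ sends points with $\pm u\ge\theta$ to points with $\pm u\ge\theta'$. If two points of $Q$ satisfy $|\Delta v|\le\Delta u$, then so do their images, and $\Delta u$ is multiplied by at least $\theta'$. If instead $|\Delta u|\le|\Delta v|$, then $|\Delta v|$ is multiplied by at most $e^{-2\eta}$. For $s\in[-1,1]$ put
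\[
G_{0,s}=[-1,1]\times\{s\},\qquad G_{n+1,s}=g_n(G_{n,s}\cap Q).
\]
Each $G_{n,s}$ is a $1$-Lipschitz graph over a $u$-interval containing $[-1,1]$. It depends continuously on $s$ and lies in $\{|v|\le\theta\}$ for $n\ge1$. The maps $g_n$ preserve the left-to-right order on these graphs.

Next put
\[
W_m(z)=\{x\in\R^2: f^n(x)\in B_n(z)\text{ for all }n\ge m\}.
\]
By the same estimates, $\Psi_m^{-1}f^m(W_m(z))$ is a $1$-Lipschitz graph over the $v$-interval $[-1,1]$, contained in $\{|u|<\theta\}$. So $W_m(z)$ is an arc, and it lies in the relative interior of $W_{m+1}(z)$. The \emph{stable curve} of $z$ is
\[
W^s(z)=\bigcup_mW_m(z)=\{x:|f^n(x)-f^n(z)|=O(e^{-3\eta n})\}.
\]
This is the Pesin stable manifold, or the strong stable manifold if $z$ is periodic. We give it the topology of a line. The displayed estimate is uniform on $W_m(z)$, with a constant depending only on $m$ and $\ell$. Conversely, any set on which it is uniform lies in some $W_m(z)$. Hence two stable curves are either disjoint or equal as lines, and $f$ maps stable curves onto stable curves.

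A \emph{stable arc} is a subarc of some $W_m(z)$, and a \emph{branch} is a component $\Gamma$ of $W^s(z)\setminus\{z\}$. Its \emph{limit set} is
\[
L(\Gamma)=\bigcap_m\overline{\Gamma\setminus W_m(z)}.
\]
If $\Gamma\subset A$, this is a nonempty subcontinuum of $A$. A \emph{connection} is a branch of a periodic point which is contained in $M$ and whose limit set is a single, necessarily periodic, point. Neither periodic point is required to be hyperbolic.

The following results will be used only in Section~\ref{sec:henon}.

\begin{prop}[\cite{CP,CPT}]\label{prop:CPT}
Let $f$ be a mildly dissipative disc map.
\begin{enumerate}
\item The support of every invariant measure lies in the closure of the set of periodic points.
\item If $f$ has zero topological entropy, then its set of periods is the union of a finite set and finitely many sets of the form $\{m2^k:k\ge0\}$.
\end{enumerate}
\end{prop}

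\section{Stable Curves and Separation in Dissipative Discs}\label{sec:sep}

The disc $f^n(M)$ loses area faster than the box $B_n(z)$, so it has short crosscuts to the left and to the right of $f^n(z)$. Our first lemma pulls these crosscuts back and obtains a closed set through $z$ which separates $M$ and which no stable arc can cross.

\begin{lem}\label{lem:sides}
For each regular point $z$ there is a partition $M=M^-(z)\cup S(z)\cup M^+(z)$, with $M^\pm(z)$ open and connected and $W_0(z)\subset S(z)$, which has the following properties.
\begin{enumerate}
\item\label{it:local} For some $\delta>0$ depending only on $\ell$, the points within $\delta$ of $z$ which lie to the right of $W_0(z)$ belong to $M^+(z)$, and those to the left belong to $M^-(z)$.
\item\label{it:sat} Every stable arc contained in $M$ lies in one of the three sets.
\item\label{it:disj} Let $z'$ be regular, with $z'\notin S(z)$ and $z\notin S(z')$. If $|f^n(z)-f^n(z')|$ does not tend to zero, then $S(z)\cap S(z')=\emptyset$.
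\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Step 1:} \emph{The crosscuts.}

The set $U_n=\Psi_n^{-1}f^n(M)$ is an open topological disc containing all the graphs $G_{n,s}$. By (R1), its area is at most $\ell^2e^{-\eta n}\area(D)$. So there is $n_0\ge1$, depending only on $\ell$, such that this area is less than $(1-\theta)^2$ for $n\ge n_0$. By Fubini's theorem there are $\xi_n^+\in(\theta,1)$ and $\xi_n^-\in(-1,-\theta)$ such that none of the four segments
\[
\{\xi_n^\pm\}\times(\theta,1),\qquad\{\xi_n^\pm\}\times(-1,-\theta)
\]
is contained in $U_n$.

As $s$ varies, the points of $G_{n,s}$ over $\xi_n^\pm$ form a connected subset of $\{|v|\le\theta\}$. Let $\sigma_n^\pm$ be the component of $U_n\cap\{u=\xi_n^\pm\}$ containing this subset. It is a crosscut of $U_n$, and by our choice it is contained in $Q$. Hence $C_n^\pm=f^{-n}\Psi_n(\sigma_n^\pm)$ is a crosscut of $M$. Let $M_n^\pm$ be its side not containing $z$.

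The arc $W_0(z)$ lies in $M$ and misses $C_n^\pm$, because its image in $U_n$ lies in $\{|u|<\theta\}$. Each $G_{n,s}$ meets that image and crosses $\sigma_n^\pm$ exactly once. Therefore
\begin{equation}\label{eq:side}
\text{for }(u,v)\in G_{n,s}:\qquad f^{-n}\Psi_n(u,v)\in M_n^\pm\iff\pm(u-\xi_n^\pm)>0.
\end{equation}

\textbf{Step 2:} \emph{The sides are nested.}

The connected set $g_n(\sigma_n^+)\subset U_{n+1}$ lies in $\{u\ge\theta'\}$, so it misses $\sigma_{n+1}^+$. It also meets $G_{n+1,0}$. Thus \eqref{eq:side} gives $C_n^+\subset M_{n+1}^+$. Now $M\setminus M_{n+1}^+$ is connected, contains $z$ and misses $C_n^+$. It follows that $M_n^+\subset M_{n+1}^+$. Likewise $M_n^-\subset M_{n+1}^-$.

Again by \eqref{eq:side}, each of the disjoint crosscuts $C_n^+,C_n^-$ lies on the side of the other which contains $z$. So the connected set $M_n^-\cup C_n^-$ misses $C_n^+$ and is disjoint from $M_n^+$. We may therefore define the partition by $M^\pm(z)=\bigcup_{n\ge n_0}M_n^\pm$.

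\textbf{Step 3:} \emph{The three properties.}

Choose $\delta$ such that every $x$ within $\delta$ of $z$ satisfies $f^n(x)\in B_n(z)$ for $n\le n_0$. If $x$ is to the right of $W_0(z)$, there is a first $n>n_0$ with $f^n(x)\notin B_n(z)$. Then $\Psi_n^{-1}f^n(x)$ is a point of some $G_{n,s}$ with $u>1$. By \eqref{eq:side} we get $x\in M^+(z)$. The left side is symmetric, which proves \eqref{it:local}.

Suppose a stable arc $E\subset M$ meets both $M^+(z)$ and its complement. Then it meets $C_n^+$ for all large $n$. Since it meets both $C_{n-1}^+$ and $C_n^+$, the set $\Psi_n^{-1}f^n(E)$ has diameter at least $\theta'-1$. On the other hand, $\diam f^n(E)=O(e^{-3\eta n})$, so this diameter tends to zero by (R1). This contradiction, and the same one for $M^-(z)$, prove \eqref{it:sat}.

For \eqref{it:disj}, assume that $z'\in M^+(z)$ and $z\in M^-(z')$; the signs play no role. Choose $n$ with $z'\in M_n^+(z)$, $z\in M_n^-(z')$ and $B_n(z)\cap B_n(z')=\emptyset$. Using the graph $G_{n,0}$ associated with $z'$, we can join $z'$ to $C_n^-(z')$ inside $M\cap f^{-n}(B_n(z'))$. That set contains $C_n^-(z')$ and misses $C_n^+(z)$, so $C_n^-(z')\subset M_n^+(z)$. Consequently the connected set $M\setminus M_n^+(z)$ misses $C_n^-(z')$. It contains $z$, so it lies in $M_n^-(z')$. Hence $S(z)\subset M^-(z')$.
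\end{proof}

\begin{lem}\label{lem:oneside}
If a branch $\Gamma$ is contained in $M$ and $y\in L(\Gamma)$ is regular, then $\Gamma\subset M^+(y)$ or $\Gamma\subset M^-(y)$.
\end{lem}
\begin{proof}
Let $\Gamma$ be a branch of $W^s(z)$. By Lemma~\ref{lem:sides}\eqref{it:sat}, the only other possibility is $\Gamma\subset S(y)$. In that case Lemma~\ref{lem:sides}\eqref{it:local} shows that every tail $\Gamma\setminus W_m(z)$ meets $W_0(y)$. But a stable arc meeting $W^s(z)$ is contained in some $W_m(z)$.
\end{proof}

Nearby typical points are linearly ordered by these partitions.

\begin{lem}\label{lem:blocks}
Let $\mu$ be an aperiodic ergodic measure. There is an invariant Borel set $Z$ of regular points, of full measure, which splits into countably many Borel sets of positive measure, called \emph{blocks}. Each block $Y$ carries a Borel function $t\colon Y\to[0,\mu(Y)]$ such that:
\begin{enumerate}
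\item $t$ sends $\mu|_Y$ to Lebesgue measure;
\item if $t(x)=t(y)$, then $y\in W_0(x)$;
\item if $t(x)<t(y)$, then $y\in M^+(x)$ and $x\in M^-(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Split almost all regular points into countably many Borel sets $Y$ on which $D\Psi_0$ is constant and $\ell$ is bounded. Subdivide so that each $Y$ has diameter less than $\delta$, and less than $1/2$ in the linear coordinates given by $D\Psi_0$. In these coordinates the arcs $W_0(y)$, $y\in Y$, are graphs over $v$-intervals. These intervals contain a common open interval $V$, which contains the heights of all points of $Y$.

If two of the graphs meet over $V$, they are subarcs of one stable curve, so they coincide over $V$. Let $t_0(y)$ be the $u$-coordinate of $W_0(y)$ at a fixed height in $V$. Then $t_0$ satisfies (2), and it satisfies (3) by Lemma~\ref{lem:sides}\eqref{it:local}.

Stable arcs have measure zero, because their images shrink and $\mu$ has no atoms. So the distribution function of $t_0$ is continuous. Let $t$ be its composition with $t_0$, and discard the null set lying over its closed intervals of constancy. Finally, discard the sets $Y$ of measure zero and the orbits of all discarded points.
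\end{proof}

\begin{lem}\label{lem:between}
Let $Y$ be a block, and for $x\in Y$ let $O^\pm(x)\supset M^\pm(x)$ be open sets. Then almost every $x\in Y$ has the following property: for every $w\in O^\pm(x)$ there is $y\in Y$ with $w\in O^\pm(y)$ and $x\in O^\mp(y)$.
\end{lem}
\begin{proof}
For each $U$ in a countable base of $M$, put $Y_U=\{x\in Y:U\subset O^+(x)\}$. Discard the points, if any, at which $t$ attains its maximum on $Y_U$. They form a null set. If $x$ remains and $w\in O^+(x)$, choose $U$ with $w\in U\subset O^+(x)$, and then $y\in Y_U$ with $t(y)>t(x)$. The other sign is symmetric.
\end{proof}

\begin{prop}\label{prop:aperiodic}
Let $\mu$ be an aperiodic ergodic measure. For $\mu$-almost every $z$, neither branch of $W^s(z)$ is contained in $M$.
\end{prop}
\begin{proof}
The map $f$ acts bijectively on pairs $\omega=(z,\Gamma)$, where $z\in Z$ and $\Gamma$ is a branch of $W^s(z)$. It preserves the lift of $\mu$ which gives the two branches equal weight. The Borel set of pairs with $\Gamma\subset M$ is forward invariant. Up to a null set it therefore equals the invariant set $\Omega$ of pairs with $\Gamma\subset A$.

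Suppose $\Omega$ has positive measure, and let $P$ be the normalized measure on it. The nonempty compact sets $L(\omega)=L(\Gamma)\subset A$ depend on $\omega$ in a Borel way, and $f(L(\omega))=L(f\omega)$. By Lemma~\ref{lem:sides}\eqref{it:sat} we have $\Gamma\subset S(z)$, so $L(\omega)\subset S(z)$.

\textbf{Step 1:} \emph{For almost every $\omega$, the set $L(\omega)$ contains no periodic point.}

We may assume that $z$ is recurrent, is not periodic, and returns to its block under every power of $f$. Suppose $y\in L(\omega)$ is periodic. Choose a multiple $k\ge1$ of its period such that $z'=f^k(z)$ is in the block of $z$. By recurrence, $|f^n(z)-f^n(z')|$ does not tend to zero. In particular $t(z)\ne t(z')$, and Lemma~\ref{lem:sides}\eqref{it:disj} gives $S(z)\cap S(z')=\emptyset$. But $y\in L(\omega)\cap L(f^k\omega)\subset S(z)\cap S(z')$, a contradiction.

Remove a Borel null set from $\Omega$ so that $X=\bigcup_{\omega\in\Omega}L(\omega)$ contains no periodic point. This set is analytic, hence universally measurable.

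\textbf{Step 2:} \emph{The set $X$ carries an aperiodic ergodic measure.}

Choose $y(\omega)\in L(\omega)$ measurably, and let $\nu$ be a limit point of the measures $\frac1n\sum_{j<n}(f^j\circ y)_*P$. It is invariant. For open $U$, invariance of $P$ gives
\[
\nu(U)\le P\{\omega:L(\omega)\cap U\ne\emptyset\}.
\]
Letting $U$ shrink to a compact set disjoint from $X$, we see that every such set is $\nu$-null. Hence $\nu(X)=1$, and almost every ergodic component of $\nu$ is as required.

\textbf{Step 3:} \emph{The contradiction.}

Apply Lemmas~\ref{lem:blocks} and~\ref{lem:between} to the measure from Step 2, with $O^\pm=M^\pm$. We obtain a regular point $x\in X$ with the property stated in Lemma~\ref{lem:between}. There is a branch $\Gamma\subset A$ with $x\in L(\Gamma)$, and by Lemma~\ref{lem:oneside} we may assume that $\Gamma\subset M^+(x)$. Pick $w\in\Gamma$. There is a regular point $y$ with $w\in M^+(y)$ and $x\in M^-(y)$. By Lemma~\ref{lem:sides}\eqref{it:sat}, the whole branch $\Gamma$ lies in $M^+(y)$. So it misses the neighborhood $M^-(y)$ of $x$, contrary to $x\in L(\Gamma)$.
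\end{proof}

For periodic points we replace recurrence by an index argument. The passage to a covering space in Step 2 below is the device used by Brown \cite{B}.

\begin{prop}\label{prop:periodic}
Let $p$ be a periodic point which is not a hyperbolic sink. Every branch $\Gamma$ of $W^s(p)$ contained in $M$ is a connection.
\end{prop}
\begin{proof}
Let $F=f^m$, where $m$ is twice the period of $p$. Then $F$ preserves orientation and $F(\Gamma)=\Gamma$. Hence $\Gamma\subset A$, and $L=L(\Gamma)$ is an $F$-invariant continuum which does not separate the plane.

\textbf{Step 1:} \emph{The fixed points of $F$ in $L$.}

Let $q\in L$ be fixed. All points of $\Gamma$ converge to $p$, so $q$ is not a hyperbolic sink and is therefore regular. By Lemmas~\ref{lem:sides}\eqref{it:local} and~\ref{lem:oneside}, near $q$ the branch $\Gamma$ lies strictly on one side of $W_0(q)$. Since $\Gamma$ is invariant and accumulates at $q$, the map $F$ does not exchange the two sides. So the eigenvalues of $DF(q)$ satisfy $0<\lambda_1<1\le\lambda_2$.

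By the Hartman--Grobman theorem and its extension to center manifolds \cite{PT}, there are continuous local coordinates at $q$ in which
\[
F(u,v)=(\zeta(u),v/2),
\]
where $\zeta$ is increasing, $\zeta(0)=0$, and $W_0(q)$ is the axis $\{u=0\}$. We may assume that $\Gamma$ lies locally in $\{u>0\}$.

We claim that $\zeta(u)>u$ for all small $u>0$. Otherwise there are arbitrarily small forward invariant boxes $(0,a]\times[-a,a]$, each containing a point of $\Gamma$. The orbit of such a point converges to $p$ and eventually lies in $W_0(p)$. For small $a$ this is impossible, whether or not $q=p$. The claim shows that $q$ is isolated in $\Fix(F)\cap L$. Hence this set is finite.

We now alter $F$ on the side which $\Gamma$ does not visit. For small $a$, precompose it with the homeomorphism
\[
(u,v)\mapsto\big((1-\chi(v))u+\chi(v)\psi(u),\,v\big)
\]
of $[-a,0]\times[-a,a]$, extended by the identity. Here $\chi$ is a bump function with values in $[0,1]$, equal to $1$ near $0$, and $\psi$ is an increasing homeomorphism of $[-a,0]$ with $\zeta(\psi(u))=2u$ near $0$. Do this at every $q\in\Fix(F)\cap L$. The resulting orientation-preserving homeomorphism $F'$ of the plane agrees with $F$ on $\Gamma\cup L$. Each of its fixed points in $L$ is a topological saddle, so it is isolated and has index $-1$.

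\textbf{Step 2:} \emph{For $x\in\Gamma$, the sequence $F^{-n}(x)$ converges to a fixed point.}

All accumulation points of this sequence lie in $L$. Suppose one of them, $w$, is not fixed. The set $\Fix(F')\setminus L$ is closed. Let $G$ be the component of its complement containing $L$. Then $F'(G)=G$, and the universal cover $\widetilde G$ is a plane.

As $L$ does not separate the plane, it has an open disc neighborhood $V\subset G$. Fix a lift $\widetilde V$ of $V$ and a connected open neighborhood $V_0\subset V$ of $L$ with $F'(V_0)\subset V$. Choose the lift $\widetilde F$ of $F'$ which sends the copy of $V_0$ in $\widetilde V$ into $\widetilde V$. Every fixed point of $\widetilde F$ projects into $L$, so it is isolated and has index $-1$.

The backward orbit of $x$ eventually stays in $V_0$ and accumulates at $w$. Thus a small disc $U$ around the copy of $w$ satisfies $\widetilde F(U)\cap U=\emptyset$ and $\widetilde F^k(U)\cap U\ne\emptyset$ for some $k>1$. For an orientation-preserving homeomorphism of the plane, such a disc forces a simple closed curve of index $1$, by Franks' form of Brouwer's lemma \cite[Proposition 1.3]{F}. This is impossible, since all indices are negative.

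So all accumulation points are fixed. Consecutive terms of the sequence then become arbitrarily close, and since $\Fix(F)\cap L$ is finite, the sequence converges to some $q$.

\textbf{Step 3:} \emph{The branch ends at $q$.}

In the coordinates of Step 1, the points $F^{-n}(x)$ eventually lie on a small segment $I=(0,a]\times\{0\}$. We have $F^{-1}(I)\subset I$, so $I\subset A$. Two consecutive points of the backward orbit are joined by an arc in $I$ and by an arc in $\Gamma$. These arcs coincide, because $A$ contains no simple closed curve. Their backward iterates fill a tail of $\Gamma$ and converge uniformly to $q$. Hence $L=\{q\}$.
\end{proof}

Together, the two propositions give the following.

\begin{thm}\label{thm:mild}
Let $f$ be a dissipative disc map. For every aperiodic ergodic measure, both branches of almost every stable curve meet $\partial D$. The map $f$ is mildly dissipative if and only if it has no connection.
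\end{thm}

A connection between hyperbolic points is a nontransverse intersection of stable and unstable manifolds. In particular, every Kupka--Smale dissipative disc map is mildly dissipative.

\section{Discrete Spectrum in Dissipative Discs}\label{sec:spectrum}

In this section $f$ has zero topological entropy. Fix an aperiodic ergodic measure $\mu$, with $Z$ and its blocks as in Lemma~\ref{lem:blocks}. By Theorem~\ref{thm:mild} we may assume that both branches meet $\partial D$ for every $z\in Z$. The component $\gamma(z)$ of $W^s(z)\cap M$ containing $z$ is then a crosscut of $M$, contained in a stable arc. We call it a \emph{leaf}. Leaves have measure zero, any two are equal or disjoint, and $f(\gamma(z))\subset\gamma(f(z))$.

By Lemma~\ref{lem:sides}, $\gamma(z)$ lies in $S(z)$ and agrees with $W_0(z)$ near $z$. So $M^+(z)$ and $M^-(z)$ lie on different sides of $\gamma(z)$. In particular, if $x,z,y$ are in one block and $t(x)<t(z)<t(y)$, then $\gamma(z)$ separates $\gamma(x)$ from $\gamma(y)$.

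Call $J\subset Z$ \emph{convex} if, for every $z\in Z\setminus J$, the set $J$ lies on one side of $\gamma(z)$. Intersections of convex sets are convex, so every subset of $Z$ has a convex hull. A convex set meets each block in the preimage under $t$ of an interval, and hence is Borel. If $E\subset M$ is connected, then $\{z\in Z:\gamma(z)\cap E\ne\emptyset\}$ is convex.

The next lemma plays the role that arc horseshoes play in \cite{FHKOR}.

\begin{lem}\label{lem:small}
Given blocks $Y_1,\dots,Y_N$ and $a>0$, there are convex sets $J_n$, $n\ge1$, of positive measure such that $f(J_n)\subset J_{n+1}$ and $\mu(J_n\cap Y_i)\le a$ for all $n$ and $i$.
\end{lem}
\begin{proof}
In each $Y_i$ mark finitely many points, at least two, with distinct values of $t$. Do this so that every subinterval of $[0,\mu(Y_i)]$ longer than $a$ contains four of these values in its interior. A \emph{pair} will mean two consecutive marked points $x,y$ of one block.

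For a pair, let $J_0$ be the hull of $\{x,y\}$ and let $J_{n+1}$ be the hull of $f(J_n)$. All these sets have positive measure. If a path $E\subset M$ joins $\gamma(x)$ to $\gamma(y)$, then by induction $f^n(E)$ meets $\gamma(z)$ for every $z\in J_n$.

Suppose that no pair gives the required sequence. Then for each pair there is $n\ge1$ such that $J_n$ contains four consecutive marked points $x',y',x'',y''$ of one block. So $f^n(E)$ has two subpaths, one joining $\gamma(x')$ to $\gamma(y')$ and the other joining $\gamma(y'')$ to $\gamma(x'')$. We may take the first in the closed side of $\gamma(y')$ containing $x'$, and the second in the closed side of $\gamma(x'')$ containing $y''$.

These closed sides are disjoint, so their intersections with the compact set $f(D)\subset M$ are a positive distance apart. There are finitely many pairs. Hence this distance has a lower bound $\rho>0$, and the times $n$ have an upper bound $n_*$. Repeating the splitting $j$ times gives $2^j$ points whose orbits are pairwise $\rho$-separated by time $jn_*$. The entropy is then at least $(\log2)/n_*$, a contradiction.
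\end{proof}

\begin{lem}\label{lem:cycle}
Given blocks $Y_1,\dots,Y_N$ and $a>0$, there is a finite family of disjoint convex sets whose union has full measure, which is cyclically permuted by $f$ up to null sets, and whose members meet each $Y_i$ in measure at most $2a$.
\end{lem}
\begin{proof}
Take the sets $J_n$ from Lemma~\ref{lem:small}. By ergodicity their union has full measure. A \emph{chain} from $x$ to $y$ is a finite sequence of these sets in which the first contains $x$, the last contains $y$, and consecutive ones intersect. Let $d(x,y)$ be the least number of sets in such a chain, or $\infty$ if there is none. Clearly
\begin{equation}\label{eq:d}
d(f(x),f(y))\le d(x,y).
\end{equation}
The relation $d<\infty$ divides $\bigcup_nJ_n$ into convex classes of positive measure, and $f$ maps each class into a class. By recurrence and ergodicity there are finitely many classes, say $k$. They are cyclically permuted up to null sets, and each has measure $1/k$.

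For each integer $j\ge0$, the function $x\mapsto\mu\{y:d(x,y)\le j\}$ does not decrease along orbits, by \eqref{eq:d}. So it equals a constant $v_j$ almost everywhere. Call $x$ \emph{typical} if these equalities hold for all $j$. We have $v_0=0$ and $v_j\to1/k$. If $v_j>1/(2k)$, then any two typical points of one class satisfy $d\le2j$, and so $v_{2j}=1/k$. Let $m$ be the least integer with $v_m=1/k$.

Let $z$ be a typical point of a class $K$. The points $y$ with $d(z,y)=m$ have positive measure, so a positive measure of them lie on one side of $\gamma(z)$. Let $x\in K$ be any typical point on the other side. One of those points $y$ satisfies $d(x,y)\le m$. By convexity, a shortest chain from $x$ to $y$ has a member containing $z$. Since $d(z,y)=m$, this must be its first member. Thus $x$ and $z$ lie in a common $J_n$.

If $\mu(K\cap Y_i)>2a$, choose typical points $x^-,z,x^+\in K\cap Y_i$ with $t(z)-t(x^-)>a$ and $t(x^+)-t(z)>a$. The points $x^\pm$ lie on different sides of $\gamma(z)$, so one of them lies in a common $J_n$ with $z$. This gives $\mu(J_n\cap Y_i)>a$, a contradiction.
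\end{proof}

\begin{thm}\label{thm:spectrum}
Let $f$ be a dissipative disc map with zero topological entropy. Then every ergodic measure is carried by a periodic orbit or is isomorphic to an odometer, and every invariant measure has discrete spectrum. Moreover, \eqref{eq:sarnak} holds for all $x\in D$ and $\varphi\in C(D)$.
\end{thm}
\begin{proof}
Let $\mu$ be aperiodic and ergodic, and enumerate its blocks. Let $\mathcal P_j$ be the family given by Lemma~\ref{lem:cycle} for the first $j$ blocks and $a=1/j$. Pass to an invariant set $Z'\subset Z$ of full measure on which every $\mathcal P_j$ is a cyclically permuted partition. We also require that all points of $Z'$ satisfy the conclusion of Lemma~\ref{lem:between}, with $O^\pm(x)$ the two sides of $\gamma(x)$.

Suppose $x,w\in Z'$ lie in the same member of every $\mathcal P_j$. If $w\notin\gamma(x)$, there is $y$ in the block of $x$ such that $\gamma(y)$ separates $x$ from $w$. By convexity, $y$ lies in the same member of $\mathcal P_j$ as $x$. Hence $0<|t(x)-t(y)|\le2/j$ for all large $j$, which is absurd. Thus $w\in\gamma(x)$. Applying this to $f^{-n}(x)$ and $f^{-n}(w)$, we get
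\[
|x-w|\le\diam f^n\big(\gamma(f^{-n}(x))\big)\qquad\text{for all }n\ge0.
\]
For almost every $x$ there is $m$ such that the backward orbit of $x$ visits the set $\{z:\gamma(z)\subset W_m(z),\ \ell(z)\le m\}$ infinitely often. Along these times the right-hand side tends to zero, so $x=w$.

The cyclic partitions $\mathcal P_j$ therefore separate the points of a set of full measure, and they generate the Borel $\sigma$-algebra modulo $\mu$. Their finite joins are again cyclic, by ergodicity. Hence $\mu$ is isomorphic to an odometer.

Now let $\mu$ be any invariant measure. The spectral measure of a continuous function with respect to $\mu$ is the average of its spectral measures with respect to the ergodic components. Each of these is concentrated on the countable set of roots of unity, and so is their average. Thus $\mu$ has discrete spectrum.

Finally, $f$ extends to a homeomorphism of the one-point compactification of the open set $\bigcup_{n\ge0}f^{-n}(M)$. The only new ergodic measure is the point mass at infinity, so all invariant measures still have discrete spectrum. Now \eqref{eq:sarnak} follows from \cite[Theorem 1.2]{HWY}.
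\end{proof}

\section{Mild Dissipation in the H\'enon Family}\label{sec:henon}

Consider the real H\'enon map
\[
H(x,y)=(x^2+c-by,\ x),\qquad 0<|b|<1.
\]
Choose $R\ge1$ such that $x^2+c\ge5|x|$ for $|x|\ge R$, and put
\[
N=\{|x|\le R,\ |y|\le2R\},\qquad V=\{|x|\ge R,\ |y|\le2|x|\}.
\]
We have $H(N)\subset N\cup V$ and $H(V)\subset V$, and on $V$ the new first coordinate is at least $3|x|$. Outside $N\cup V$ the map at least halves $|y|$. So a bounded forward orbit eventually enters $N$ and never leaves it afterwards. The set $K$ of points with bounded full orbit is a compact subset of $N$, and it carries all invariant measures. We first fit this dynamics into a disc.

\begin{lem}\label{lem:disc}
There are a $C^\infty$ dissipative disc map $f$ and a hyperbolic fixed sink $o\notin N$ such that $N\subset M$, $f=H$ on $N$, and every full $f$-orbit in $D$ either lies in $N$ or converges to $o$ in forward time.
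\end{lem}
\begin{proof}
Choose $T\ge3R$ with $|x^2+c-by|\le T$ on $N$. Let $\kappa\colon\R\to(-2T,2T)$ be a smooth diffeomorphism which is the identity on $[-T,T]$ and satisfies $0<\kappa'\le1$ everywhere and $\kappa'\le1/(8T+4)$ on $[3T,\infty)$. Put
\[
f(x,y)=(\kappa(x^2+c-by),\ x).
\]
This embedding has Jacobian $b\kappa'$ and maps $[-2T,2T]\times[-3T,3T]$ into its interior. Rounding the corners gives $D$.

On $V\cap D$ the new first coordinate is at least $\min(3|x|,T)$. Hence $V\cap D$ is forward invariant, and its orbits enter the forward invariant rectangle $[T,2T]\times[-2T,2T]$. There $f$ is a contraction for the norm $\max(|x|,|y|/2)$, with a fixed point $o$. As for $H$, a point outside $N\cup V$ cannot have a bounded backward orbit.
\end{proof}

For hyperbolic points the next lemma goes back to Ushiki \cite{U}. We give an argument which also allows a neutral eigenvalue.

\begin{lem}\label{lem:noconn}
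The map $f$ of Lemma~\ref{lem:disc} has no connection.
\end{lem}
\begin{proof}
Let $\Gamma\subset W^s(p)$ be a connection ending at $q$. By Lemma~\ref{lem:disc}, its orbit lies in $N$, so it is also a connection for $H$. Take an iterate $F$ of $H$ which fixes $p$ and $q$ and has positive eigenvalues at both. Regard $F$ as an automorphism of $\C^2$. Estimates like those above show that the set $K_\C$ of complex points with bounded full orbit is compact. In particular, the algebraic set of fixed points of $F$ is finite.

The complex strong stable manifold of $p$ is the image of an injective holomorphic immersion $\psi\colon\C\to\C^2$. The eigenvalues at $q$ satisfy $0<\lambda_1<1\le\lambda_2$. The points other than $q$ whose backward orbits converge to $q$ lie on finitely many injectively immersed holomorphic copies of $\C$, all of whose points converge to $q$ in backward time. For $\lambda_2>1$ this is the unstable manifold. For $\lambda_2=1$ these are the asymptotic curves, or repelling petals, of an isolated semi-parabolic point; see \cite{Ue,Ha,DL}. One of these curves, parametrized by $\phi\colon\C\to\C^2$, contains uncountably many points of $\Gamma$.

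The set $\{(s,t):\psi(s)=\phi(t)\}$ therefore has non-isolated points. These form a closed subset of $\C^2$, and near each of them the two immersed curves coincide. Since $\phi$ is injective, this subset is the graph of a holomorphic injection $h$ on a nonempty open set $O\subset\C$. The graph is closed, so $|h(s)|\to\infty$ as $s$ tends to any finite boundary point of $O$.

Extend $1/h$ by zero outside $O$. On $\C\setminus h^{-1}(0)$, which omits at most one point, this function is continuous, and it is holomorphic wherever it is nonzero. By Rad\'o's theorem it is holomorphic. Its zero set is thus discrete, and $O$ is dense in $\C$. But $\psi(O)\subset K_\C$. So $\psi$ is bounded and hence constant, a contradiction.
\end{proof}

\begin{thm}\label{thm:henon}
Let $H$ be a real H\'enon map with $0<|b|<1$.
\begin{enumerate}
\item For every ergodic measure not carried by a hyperbolic sink, both branches of almost every stable curve are unbounded.
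\item The support of every invariant measure lies in the closure of the set of periodic points.
\item If $H|_K$ has zero topological entropy, then every ergodic measure is periodic or isomorphic to an odometer, every invariant measure has discrete spectrum, and \eqref{eq:sarnak} holds along every bounded forward orbit.
\item If $H|_K$ has zero topological entropy, then the set of periods of $H$ is the union of a finite set and finitely many sets of the form $\{m2^k:k\ge0\}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{lem:noconn} and Theorem~\ref{thm:mild}, the map $f$ is mildly dissipative. A stable branch of $H$ contained in $N$ has its whole forward orbit in $N$, so it is also a stable branch of $f$, and it does not meet $\partial D$. Hence almost no branch is contained in $N$. As $R$ can be arbitrarily large, this proves (1).

By Lemma~\ref{lem:disc}, the ergodic measures of $f$ are those of $H$ together with the point mass at $o$. In particular, $f$ and $H|_K$ have the same topological entropy. Every bounded forward orbit of $H$ is eventually an orbit of $f$. So (3) follows from Theorem~\ref{thm:spectrum}, while (2) and (4) follow from Proposition~\ref{prop:CPT}.
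\end{proof}

\end{document}
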